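\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
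\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\rightsquigarrow}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Von Neumann equivalence is not generated by\\[0.5ex] measure equivalence and W$^*$-equivalence}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Measure equivalence and W$^*$-equivalence of countable groups both imply von Neumann equivalence. We prove that they do not generate it. We construct two finitely presented groups that are von Neumann equivalent and not virtually isomorphic, although each of them is superrigid for measure equivalence, for W$^*$-equivalence and, more generally, for all couplings whose underlying von Neumann algebra is amenable. We also find a von Neumann equivalence class that contains continuum many such superrigid groups, no two of which are virtually isomorphic.
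\end{abstract}

\section{Introduction and main results}

Ishan, Peterson and Ruth \cite{IPR19} call two countable groups \emph{von Neumann equivalent} if they admit a \emph{coupling}: a pair of commuting, trace preserving actions on a semifinite von Neumann algebra $\cM$, each with a fundamental domain of finite trace. Abelian couplings are the measure equivalences of Gromov. A \emph{W$^*$-equivalence}, i.e.\ an isomorphism $L(G) \cong L(G')$, gives a coupling with $\cM = B(\ell^2(G'))$. A \emph{virtual W$^*$-equivalence} between groups with infinite conjugacy classes (icc), i.e.\ a nonzero bifinite $L(G)$-$L(G')$-bimodule $K$, gives a coupling with $\cM = B(K) \ovt R$, where $R$ is the hyperfinite II$_1$ factor. In these three cases $\cM$ is amenable, and we speak of an \emph{amenable coupling} whenever this is so.

Measure equivalence does not imply W$^*$-equivalence \cite{CI11}. By the isomorphism $L(\F_2) \cong L(\F_\infty)$ announced in \cite{OAI26}, the converse fails as well. So von Neumann equivalence is coarser than each of the two relations that it unifies. This leaves a more basic question: is it anything more than the equivalence relation that they generate? As far as we know, this has been open since \cite{IPR19}, and all von Neumann equivalent groups in the literature are joined by a chain of measure equivalences and virtual W$^*$-equivalences. The difficulty is that the intermediate groups of such a chain are arbitrary. Also, invariants like amenability, property~(T) and proper proximality cannot help, because they are preserved by all couplings \cite{IPR19}.

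Our first main result answers this question.

\begin{letterthm}[See Theorem \ref{thm.final}]\label{thm.A}
There exist two finitely presented icc groups that are von Neumann equivalent, but that cannot be joined by a finite chain of amenable couplings. In particular, no finite chain of measure equivalences and (virtual) W$^*$-equivalences joins them.

There also exists a family of continuum many countable icc groups that are all von Neumann equivalent, and no two of which can be joined by such a chain.
\end{letterthm}

By \cite[Theorem 1.5]{IPR19} and \cite[Proposition 4.8]{DV25}, the II$_1$ factors of the groups in this family are all W$^*$-correlated in the sense of Drimbe and Vaes. In \cite[Theorem A]{DV25}, continuum many von Neumann equivalence classes are constructed. Theorem \ref{thm.A} shows how large a single class can be.

We control the intermediate groups of a chain by proving superrigidity. The first superrigid groups for measure equivalence were found in \cite{Kid10}, and for W$^*$-equivalence in \cite{IPV13}. Our groups have both properties.

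\begin{letterthm}[See Theorem \ref{thm.final}]\label{thm.B}
Let $G$ be one of the groups of Theorem \ref{thm.A} and let $\Lambda$ be any countable group. If there is an amenable coupling between $G$ and $\Lambda$, there is a homomorphism $\Lambda \to G$ with finite kernel and with image of finite index. If $L(\Lambda) \cong L(G)$, then $\Lambda \cong G$.
\end{letterthm}

So superrigidity for both measure equivalence and W$^*$-equivalence does not imply superrigidity for von Neumann equivalence.

To describe the groups, fix an icc hyperbolic group $\Gamma$ with property~(T) and without outer automorphisms. Call a countable simple graph \emph{admissible} if it is locally finite, contains no triangle and has all degrees at least $2$. For such a graph $\cG$, take the graph product of copies of $\Gamma$, let $\Gamma$ act by conjugation on all vertex groups, and denote the semidirect product by $G_\cG$. For finite graphs without edges, groups of this form were proven to be W$^*$-superrigid in \cite{CDD20}, and we borrow from there the use of a diagonal subgroup as a source of rigidity. We analyze all couplings between the groups $G_\cG$.

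\begin{letterthm}[See Theorem \ref{thm.structure} and Proposition \ref{prop.converse}]\label{thm.C}
Let $\cG$ and $\cG'$ be admissible graphs. Every coupling between $G_\cG$ and $G_{\cG'}$ has a canonical common fundamental domain $e$, and $e \cM e$ contains a canonical quantum isomorphism between $\cG$ and $\cG'$. Conversely, every quantum isomorphism with entries in a tracial von Neumann algebra gives rise to a coupling.
\end{letterthm}

The proof follows the method that is used in \cite{DV25} to compare W$^*$-correlated tensor products and graph products. One intertwines a family of subalgebras on either side into the family on the other side, in the presence of an arbitrary coefficient algebra. Playing the two directions against each other gives a matrix of projections with orthogonal rows and columns; see \cite[Lemma 4.15]{DV25} and its precursor \cite[Theorem 3.11]{Vae08}. In \cite{DV25}, the conclusions are drawn from nonzero entries of this matrix. We keep the entire matrix. Inside certain copies of $\Gamma^3$, stable solidity and the diagonal subgroup force its entries to commute. Along the graph they need not commute, and this is what makes room for new couplings.

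In Section \ref{sec.superrigid}, we deduce superrigidity by a noncommutative form of Furman's argument \cite{Fur99}, with the uniqueness principle of \cite{BFS13}. In Section \ref{sec.graphs}, we construct graphs that are quantum isomorphic, but that have no quantum symmetry in any amenable finite von Neumann algebra. There we use the encoding of linear systems by graphs from \cite{AMR19,RS22}. Related constructions of graphs with prescribed quantum symmetries appear in \cite{DRS23,DS26}.

\section{Preliminaries}

All groups are countable and all von Neumann algebras have separable predual.

\subsection{Couplings}\label{sec.couplings}

A \emph{fundamental domain} for an action $\si$ of $G$ on $\cM$ is a projection $p$ with $\sum_{g} \si_g(p) = 1$. A \emph{coupling} between $G$ and $G'$ consists of a von Neumann algebra $\cM$ with a faithful normal semifinite trace $\Tr$, and commuting trace preserving actions $\si$ of $G$ and $\si'$ of $G'$ that have fundamental domains $p$ and $p'$ of finite trace. Primed groups always act through $\si'$. Note that $\Tr(m) = \Tr(p)$ for every positive $m$ with $\sum_g \si_g(m) = 1$.

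We recall the following from \cite{IPR19}. For $H' < G'$, the fixed point algebra $\cM^{H'}$ has the faithful normal trace $\Tr_{H'}(x) = \Tr(p_0 x p_0)$, where $p_0$ is a fundamental domain for $H'$. This trace does not depend on $p_0$, so that it is invariant under $\si$. For $H'_0 < H'$ and positive $a \in \cM^{H'_0}$, we have
\begin{equation}\label{eq.traces}
\Tr_{H'_0}(a) = \Tr_{H'}\Bigl(\sum_{g \in H'/H'_0} \si'_g(a)\Bigr) \; .
\end{equation}
If $\cM_1$ couples $G$ with $\Lambda$ and $\cM_2$ couples $\Lambda$ with $G'$, then $(\cM_1 \ovt \cM_2)^\Lambda$, with the trace $\Tr_\Lambda$, couples $G$ with $G'$. When $\cM_1 = L^\infty(\Sigma)$, this algebra is isomorphic to $L^\infty(\Sigma/\Lambda) \ovt \cM_2$. So the composition of an abelian and an amenable coupling is amenable.

An isomorphism $L(G) \cong L(G')$ gives the coupling $B(\ell^2(G'))$, in which $\Tr(p) = \Tr(p') = 1$. If $G$ and $G'$ are icc and $K$ is a nonzero bifinite bimodule, we let both groups act by conjugation on $B(K) \ovt R$. To find $p'$, write $K = r(\C^n \ot \ell^2(G'))$ and note that $r \ot 1$ is equivalent, in the factor $M_n(\C) \ovt L(G') \ovt R$, to a projection in $M_n(\C) \ovt 1 \ovt R$. One finds $p$ in the same way.

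\subsection{Partitions and two-sided intertwining}

Fix a coupling. A \emph{piece} $(z,H,H')$ consists of subgroups $H < G$, $H' < G'$ and an $(H \times H')$-invariant projection $z$ with $\Tr_H(z) < \infty$ and $\Tr_{H'}(z) < \infty$. For instance, $(1,G,G')$ is a piece. We fix a piece for the rest of this section. The following definition adapts the intertwining relation of \cite{Sak09} to noncommutative couplings.

\begin{definition}
Let $Y'$ be a countable $H'$-set. A \emph{$Y'$-subpartition} is a family $(a_y)_{y \in Y'}$ of positive elements with $\si'_g(a_y) = a_{gy}$ for all $g \in H'$ and $\sum_y a_y \leq z$. It is a \emph{partition} if the sum equals $z$. It is \emph{$H_0$-invariant}, for $H_0 < H$, if every $a_y$ is fixed by $H_0$. We write $H_0 \loc Y'$ if an $H_0$-invariant $Y'$-partition exists. We use the same terminology with the roles of $H$ and $H'$ exchanged.
\end{definition}

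Partitions can be pushed forward along equivariant maps, by summing over the fibers.

\begin{lemma}\label{lem.basic}
Let $H_0 < H$ and let $a$, $b$ be $H_0$-invariant subpartitions indexed by $Y'$, $Z'$.
\begin{enumerate}
\item The elements $a_y^{1/2} b_w a_y^{1/2}$ form an $H_0$-invariant $(Y' \times Z')$-subpartition. It is a partition if $a$ and $b$ are.
\item If $H_0$ is infinite and $H'$ acts freely on $Y' \times Z'$, then $a_y b_w = 0$ for all $y$ and $w$.
\item If the supports of the sums of all $H_0$-invariant $Y'$-subpartitions have join $z$, then $H_0 \loc Y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) is immediate. In (ii), $m = a_y^{1/2} b_w a_y^{1/2}$ has finite trace by \eqref{eq.traces}. The function $g \mapsto \Tr(\si_g(p) m)$ on $G$ is then summable and constant on the infinite sets $H_0 g$. So $m = 0$. In (iii), a countable convex combination gives an $H_0$-invariant subpartition $(a_y)$ whose sum $S$ has support $z$. Then $(S^{-1/2} a_y S^{-1/2})$ is an $H_0$-invariant partition.
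\end{proof}

The next two statements are the counterparts for couplings of \cite[Lemmas 4.14 and 4.15]{DV25}.

\begin{lemma}\label{lem.finite-orbit}
Let $Y$ be a countable $H$-set and $(a_{y'})_{y' \in Y'}$ an $H_0$-invariant partition. For every $y' \in Y'$, let $(b_{y,y'})_{y \in Y}$ be a $Y$-partition, and assume that $\si'_g(b_{y,y'}) = b_{y,gy'}$ for all $g \in H'$. Then $a_{y'} b_{y,y'} = 0$ whenever the $H_0$-orbit of $y$ is infinite.
\end{lemma}
\begin{proof}
The elements $c_y = \sum_{y'} a_{y'}^{1/2} b_{y,y'} a_{y'}^{1/2}$ belong to $\cM^{H'}$, have sum $z$ and satisfy $\si_h(c_y) = c_{hy}$ for $h \in H_0$. So $y \mapsto \Tr_{H'}(c_y)$ is an $H_0$-invariant finite measure on $Y$. It vanishes on infinite orbits.
\end{proof}

We call an $H$-set $Y$ \emph{rigid} if for every $y \in Y$, the only finite orbit of the stabilizer of $y$ is $\{y\}$. A \emph{matching} between $Y$ and $Y'$ is a family of projections $z_{y,y'}$ with $\si_g \si'_{g'}(z_{y,y'}) = z_{gy,g'y'}$ for $g \in H$, $g' \in H'$, in which every row and every column has sum $z$.

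\begin{proposition}\label{prop.matching}
Let $Y$ be a rigid $H$-set and $Y'$ a rigid $H'$-set. Assume that $\operatorname{Stab}(y) \loc Y'$ for all $y \in Y$ and $\operatorname{Stab}(y') \loc Y$ for all $y' \in Y'$. Then there is a matching between $Y$ and $Y'$.
\end{proposition}
\begin{proof}
Choose invariant partitions for orbit representatives and translate them. We get $(H \times H')$-equivariant families $a_{y,y'}$ and $b_{y,y'}$, where the rows of $a$ and the columns of $b$ are partitions. By Lemma \ref{lem.finite-orbit}, $a_{y,y'} b_{x,y'} = 0$ for $x \neq y$, so that $a_{y,y'} = a_{y,y'} b_{y,y'}$. By symmetry, $b_{y,y'} = b_{y,y'} a_{y,y'}$. Taking adjoints, $a_{y,y'} = b_{y,y'}$ and this element is a projection.
\end{proof}

\subsection{From couplings to bimodules}

Put $\cN = \cM \rtimes (G \times G')$, with canonical unitaries $u_g$ and $v_{g'}$. The elements $v_{g'} p' v_{h'}^*$ are matrix units. So $\cN = P \ovt B(\ell^2(G'))$, where $P \cong p' \cN p'$ is tracial and $v$ is the right regular representation. The commutant of $v(G')$ in $\cN$ is $B := P \ovt L(G')$. It contains the copy of $L(G)$ generated by the $u_g$. This turns $L^2(B) = L^2(P) \ot \ell^2(G')$ into an $L(G)$-$B$-bimodule. It is coarse as an $L(G)$-$P$-bimodule, because $L(G)$ is contained in the type~I factor generated by $p$ and the $u_g$, which commutes with the right action of $P$.

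For $H'_0 < G'$, the commutant of $v(H'_0)$ in $\cN$ is the basic construction for $P \ovt L(H'_0) \subset B$. Up to a scalar, its canonical trace is $x \mapsto \Tr(p_0 x p_0)$, where $p_0$ is the fundamental domain for $H'_0$ given by a sum of translates of $p'$.

We call a bimodule \emph{right finite} if it is nonzero and finitely generated as a right Hilbert module.

\begin{lemma}\label{lem.dictionary}
Let $H_0 < H$, $H'_0 < H'$ and let $c \leq z$ be an $(H_0 \times H')$-invariant projection in $\cM$. If $c L^2(B)$ has a right finite $L(H_0)$-$(P \ovt L(H'_0))$-subbimodule, there is a nonzero $H_0$-invariant $H'/H'_0$-subpartition with sum at most $c$.
\end{lemma}
\begin{proof}
The projection $d \leq c$ onto the subbimodule belongs to $\cN$, commutes with $u(H_0)$ and $v(H'_0)$, and has finite trace in the basic construction. Let $a = E_\cM(d)$. Then $0 \neq a \leq c$, the element $a$ is $(H_0 \times H'_0)$-invariant, and $\Tr_{H'_0}(a) < \infty$. By \eqref{eq.traces}, $S = \sum_{g \in H'/H'_0} \si'_g(a)$ is an integrable, $H_0$-invariant operator affiliated with $c \cM^{H'} c$. Take $k$ such that the spectral projection $r = 1_{(0,k]}(S)$ is nonzero. The elements $k^{-1} r \si'_g(a) r$ form the required subpartition.
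\end{proof}

We use two results from deformation/rigidity theory, which we state in terms of bimodules.

\begin{theorem}\label{thm.cited}
\begin{enumerate}
\item {\rm (\cite[Theorem 4.3]{IPP08})} Let $A$ be a II$_1$ factor with property~(T) and $M = M_1 \ast_N M_2$ a tracial amalgamated free product. Every right finite $A$-$M$-bimodule has a right finite $A$-$M_i$-subbimodule for some $i$.
\item {\rm (\cite[Lemma 5.2]{DV25})} Let $\Gamma$ be a nontrivial icc hyperbolic group and denote by $\Gamma_1,\Gamma_2,\Gamma_3$ the factors of $\Gamma^3$. Let $P$ be tracial and let $K$ be a right finite $L(\Gamma^3)$-$(P \ovt L(\Gamma^3))$-bimodule that is coarse as an $L(\Gamma^3)$-$P$-bimodule. For every $i$, there is a $j$ such that $K$ has a right finite $L(\Gamma_i)$-$(P \ovt L(\Gamma_j))$-subbimodule.
\end{enumerate}
\end{theorem}

In (ii), we use that $L(\Gamma)$ is stably solid, which follows from \cite{PV14}; see \cite[Section 3]{DV25}. The conclusion of (i) also holds when $M$ is generated by an increasing sequence of subalgebras $M_i$. Indeed, by property~(T), the conditional expectations then converge uniformly on the unit ball of $A$.

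\section{\boldmath Couplings between the groups $G_\cG$}

Fix a nontrivial icc hyperbolic group $\Gamma$ with property~(T), all of whose automorphisms are inner. By Mostow rigidity, one can take a maximal cocompact lattice in $\operatorname{PSp}(2,1)$.

Let $\cG$ be an admissible graph with vertex set $S$ and adjacency relation $\sim$. Let $W$ be the graph product of the groups $\{a_s \mid a \in \Gamma\} \cong \Gamma$, $s \in S$. Define $G = G_\cG = W \rtimes \Gamma$ by $\gamma a_s \gamma^{-1} = (\gamma a \gamma^{-1})_s$. If $\cG$ is finite, $G$ is finitely presented. For $F \subset S$, we have the subgroups $W_F$ generated by the vertex groups in $F$, and $G_F = W_F \rtimes \Gamma$.

A word $(a_1)_{s_1} \cdots (a_n)_{s_n}$ with all $a_i \neq 1$ is \emph{reduced} if there are no $i < j$ with $s_i = s_j$ and $s_k \sim s_i$ for all $i < k < j$. By \cite{Gre90}, two reduced words represent the same element if and only if they differ by interchanges of consecutive syllables with adjacent vertices.

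For an edge $K = \{s,t\}$, the map $a_s b_t \gamma \mapsto (a\gamma,b\gamma,\gamma)$ is an isomorphism $G_K \to \Gamma^3$. It sends $\Gamma$ to the diagonal. We define the $G$-set of \emph{planes} $\cP = \bigsqcup_K G/G_K$, where $K$ runs through the edges.

\begin{lemma}\label{lem.groups}
\begin{enumerate}
\item The conjugation action of $\Gamma$ on $G \setminus \{1\}$ has no finite orbit. In particular, $G$ is icc.
\item The $G$-set $\cP$ is rigid.
\item Let $K$ be an edge and $w \in \cP$ a plane different from $G_K$. The stabilizer of $w$ in $G_K$ is contained in a $G_K$-conjugate of $G_{\{s\}}$ for some $s \in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma \in \Gamma$ commutes with $n \in W$, it commutes with every syllable of $n$. Since $\Gamma$ is icc, (i) follows.

(ii) If $\gamma$ fixes $nG_L$, it commutes with the unique shortest element of $n W_L$. So the only planes with a finite $\Gamma$-orbit are the $G_L$. If $s \in K \setminus L$, the orbit of $G_L$ under $W_{\{s\}}$ is infinite.

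(iii) After translating by $W_K$, we have $w = n G_L$, where $n$ is shortest in $W_K n W_L$. So no reduced word for $n$ starts with a syllable in $K$ or ends with a syllable in $L$. If $k\gamma \in G_K$ fixes $w$, then $k \cdot \gamma n \gamma^{-1} = n \cdot l$ for some $l \in W_L$, and both sides are reduced. Every syllable of $k$ can be moved to the front on the left hand side. It must thus be a syllable of $l$ whose vertex is adjacent to all vertices occurring in $n$. So $k \in W_J$, where $J$ is the set of $s \in K \cap L$ with this adjacency property. If $n = 1$, then $L \neq K$. If $n \neq 1$, we use that $\cG$ has no triangle. In both cases, $J \neq K$.
\end{proof}

The following uniqueness principle will be used several times.

\begin{lemma}\label{lem.unique}
Let $\si$ and $\theta$ be trace preserving actions of $G$, resp.\ $\Gamma$, on $(\cM,\Tr)$ with $\theta_\gamma \si_g \theta_\gamma^{-1} = \si_{\gamma g \gamma^{-1}}$. Let $f$ be a $\theta$-invariant fundamental domain for $\si$. Every $\theta$-invariant $x \in \cM$ with $\Tr(x^* x) < \infty$ satisfies $x = fxf$.
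\end{lemma}
\begin{proof}
The function $g \mapsto \Tr(x^* \si_g(f) x)$ is summable and invariant under conjugation by $\Gamma$. By Lemma \ref{lem.groups}(i), it vanishes outside $g = 1$. So $x = fx$. The same holds for $x^*$.
\end{proof}

We use Bichon's version \cite{Bic03} of quantum symmetry.

\begin{definition}
A \emph{quantum isomorphism} between graphs $\cG$ and $\cG'$ is a family of projections $(u_{s,s'})_{s \in S, s' \in S'}$ in a nonzero von Neumann algebra, in which every row and every column has sum $1$, and such that the following holds. Whenever $s \sim t$ or $s' \sim t'$, the projections $u_{s,s'}$ and $u_{t,t'}$ commute, and their product is zero unless both $s \sim t$ and $s' \sim t'$. When $\cG = \cG'$, we speak of a \emph{quantum automorphism}. It is \emph{trivial} if $u_{s,s} = 1$ for all $s$.
\end{definition}

\begin{theorem}\label{thm.structure}
Let $\cG$, $\cG'$ be admissible graphs and let $\cM$ be a coupling between $G = G_\cG$ and $G' = G_{\cG'}$. Write $\theta_\gamma = \si_\gamma \si'_\gamma$ for $\gamma \in \Gamma$.

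There is a unique $\theta$-invariant projection $e$ that is a fundamental domain for both actions. There is a quantum isomorphism $(u_{s,s'})$ between $\cG$ and $\cG'$ in $e \cM e$ such that $u_{s,s'}$ is fixed by $\theta$ and by $\si_{a_s} \si'_{a_{s'}}$ for all $a \in \Gamma$.
\end{theorem}

\begin{proof}
{\bf Part 1.} We prove that there is a matching $(z_{x,x'})$ between $\cP$ and $\cP'$ in the piece $(1,G,G')$.

Fix an edge $K$ and a nonzero $(G_K \times G')$-invariant projection $c$. Since $G_K$ has property~(T), there is a finite $F \subset S'$ such that $cL^2(B)$ has a right finite $L(G_K)$-$(P \ovt L(G'_F))$-subbimodule. Take $F$ minimal. If $s,t \in F$ are distinct and not adjacent, then
$$G'_F = G'_{F \setminus \{s\}} \ast_{G'_{F \setminus \{s,t\}}} G'_{F \setminus \{t\}} \; ,$$
and Theorem \ref{thm.cited}(i) contradicts the minimality. So $F$ is contained in an edge. Lemma \ref{lem.dictionary} then gives a nonzero $G_K$-invariant $\cP'$-subpartition with sum at most $c$. As $c$ was arbitrary, $G_K \loc \cP'$ by Lemma \ref{lem.basic}(iii). The same holds with $G$ and $G'$ exchanged. We conclude by Lemma \ref{lem.groups}(ii) and Proposition \ref{prop.matching}.

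\medskip
For Parts 2--4, fix edges $K = \{s_1,s_2\}$ and $K' = \{s'_1,s'_2\}$. Put $H = G_K$, $H' = G'_{K'}$ and $z = z_{H,H'}$. By \eqref{eq.traces}, $(z,H,H')$ is a piece, and we work in this piece. Identify $H$ with $\Gamma^3$ as above, with factors $\Gamma_i$ and diagonal $\Delta$. Put $D_i = \Gamma_i \Delta$, so that $D_i = G_{\{s_i\}}$ for $i = 1,2$. We use the same notation, with primes, for $H'$.

\medskip
{\bf Part 2.} We prove that $z$ is the sum of two $(H \times H')$-invariant projections, such that in the piece given by the first one,
\begin{equation}\label{eq.directions}
\Gamma_3 \loc H'/\Gamma'_3 \;\; , \quad D_i \loc H'/D'_i \;\; , \quad \Gamma'_3 \loc H/\Gamma_3 \;\; , \quad D'_i \loc H/D_i \qquad (i = 1,2) \; ,
\end{equation}
and such that the same holds for the second one after exchanging $s'_1$ and $s'_2$.

We first claim that $\Gamma_i \loc Y' := \bigsqcup_j H'/\Gamma'_j$ for $i = 1,2,3$. Let $z - c$ be the join of the supports of the sums of all $\Gamma_i$-invariant $Y'$-subpartitions. Since $\Gamma_i$ is normal in $H$, the projection $c$ is $(H \times H')$-invariant. Assume that $c \neq 0$. As $\Tr_{H'}(c) < \infty$, the $L(H)$-$(P \ovt L(H'))$-bimodule $cL^2(B)$ has finite right dimension. After cutting by a central projection of $P \ovt L(H')$, it becomes right finite. Theorem \ref{thm.cited}(ii) and Lemma \ref{lem.dictionary} now contradict the definition of $c$. So $c = 0$ and the claim follows from Lemma \ref{lem.basic}(iii).

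Choose a $\Gamma_i$-invariant $Y'$-partition and let $c_{ij}$ be its sum over $H'/\Gamma'_j$. For $j \neq k$, the action of $H'$ on $H'/\Gamma'_j \times H'/\Gamma'_k$ is free. By Lemma \ref{lem.basic}(ii), $c_{i1},c_{i2},c_{i3}$ are orthogonal projections that do not depend on the chosen partition. They are thus $(H \times H')$-invariant. In the same way, a $\Gamma'_j$-invariant partition indexed by $Y = \bigsqcup_k H/\Gamma_k$ defines projections $c'_{kj}$ with $\sum_k c'_{kj} = z$. Since $\Gamma_i$ acts freely on $H/\Gamma_k$ for $k \neq i$, Lemma \ref{lem.finite-orbit} gives $c_{ij} c'_{kj} = 0$ for $k \neq i$. So $c_{ij} \leq c'_{ij}$, and by symmetry $c_{ij} = c'_{ij}$. Hence all rows and columns of $(c_{ij})$ have sum $z$.

Now let $i \in \{1,2\}$. Choose an edge $L \neq K$ containing $s_i$ and let $w$ be the plane $G_L$. Then $D_i$ fixes $w$, and $z \, z_{w,H'} = 0$. So the elements $z \, z_{w,w'} z$, with $w' \in \cP' \setminus \{H'\}$, form a $D_i$-invariant partition. By Lemma \ref{lem.groups}(iii), we can push it forward to a $D_i$-invariant partition indexed by $H'/D'_1 \sqcup H'/D'_2$. Let $\beta_k$ be its sum over $H'/D'_k$. For $j \neq k$, the action of $H'$ on $H'/\Gamma'_j \times H'/D'_k$ is free, so that $c_{ij} \beta_k = 0$ by Lemma \ref{lem.basic}(ii). It follows that $\beta_k = c_{ik}$ for $k = 1,2$ and that $c_{i3} = 0$.

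So $c_{33} = z$, $c_{11} = c_{22}$ and $c_{12} = c_{21}$. The last argument also applies with $H$ and $H'$ exchanged. Compressing all partitions by $c_{11}$, resp.\ $c_{12}$, Part~2 is proven.

\medskip
In Parts 3 and 4, we work in the piece $(c,H,H')$ with $c = c_{11}$.

\medskip
{\bf Part 3.} We prove that there are matchings between $H/\Delta$ and $H'/\Delta'$, and between $H/D_i$ and $H'/D'_i$ for $i = 1,2,3$.

Identify $H/\Delta$ with $\Gamma^2$ by $(\gamma_1,\gamma_2,\gamma_3) \mapsto (a,b) = (\gamma_1 \gamma_3^{-1},\gamma_2 \gamma_3^{-1})$. The maps to $H/D_1$, $H/D_2$ and $H/D_3$ are then given by $b$, $a$ and $ab^{-1}$. In these coordinates, $\Delta$ acts by conjugation. So on each of the four sets, the base point is the only finite $\Delta$-orbit, and each of them is rigid.

Since $H'/\Delta' = H'/D'_1 \times H'/D'_2$, we get $\Delta \loc H'/\Delta'$ from \eqref{eq.directions} and Lemma \ref{lem.basic}(i). By symmetry and Proposition \ref{prop.matching}, it only remains to prove that $D_3 \loc H'/D'_3$.

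Push forward to get a $\Delta$-invariant $H'/D'_3$-partition, and let $a_0$ be its element at the base point. Then $a_0 \in \cM^{D'_3}$ and $\Tr_{D'_3}(a_0) = \Tr_{H'}(c) < \infty$. Let $d$ be the element of minimal norm in the closed convex hull of $\{\si_g(a_0) \mid g \in \Gamma_3\}$ in $L^2(\cM^{D'_3})$. Then $d$ is positive and invariant under both $\Gamma_3$ and $\Delta$, and its translates form an $H'/D'_3$-subpartition.

Take a $\Gamma_3$-invariant $H'/\Gamma'_3$-partition and let $(b_r)$ be the family of its sums over the $D'_3$-orbits. Each $b_r$ is $(\Gamma_3 \times D'_3)$-invariant. Since all points of $H'/\Gamma'_3$ have stabilizer $\Gamma'_3 < D'_3$, we get $\Tr_{D'_3}(b_r) < \infty$ from \eqref{eq.traces}. Hence $\Tr_{D'_3}(d \, b_r) = \Tr_{D'_3}(a_0 b_r)$. Summing over $r$, we find that $\Tr_{D'_3}(d) = \Tr_{H'}(c)$. By \eqref{eq.traces}, the translates of $d$ form a partition.

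\medskip
{\bf Part 4.} Identifying both $H$ and $H'$ with $\Gamma^3$, we prove that there is a projection $w$ that is fixed by all $\si_g \si'_g$, $g \in \Gamma^3$, and that satisfies $\sum_{g \in \Gamma^3} \si'_g(w) = c$.

We call the elements of $H/\Delta$ points and the elements of $H/D_i$ lines of direction $i$. Denote the matchings of Part~3 by $f_{y,y'}$ for points and by $f_{\ell,\ell'}$ for lines of the same direction. Let $\ell_i(y)$ be the line of direction $i$ through $y$. We apply Lemma \ref{lem.finite-orbit} to the stabilizer of a point $y$, the partition $(f_{y,y'})_{y'}$ and the partitions $(f_{\ell,\ell_i(y')})_\ell$. This gives $f_{y,y'} \leq f_{\ell_i(y),\ell_i(y')}$. Therefore,
\begin{equation}\label{eq.incidence}
f_{\ell,\ell'} = \sum_{y' \in \ell'} f_{y,y'} \quad\text{whenever $y \in \ell$.}
\end{equation}
Let $A_y$ and $A_\ell$ be the abelian von Neumann algebras generated by the rows $f_{y,\cdot}$ and $f_{\ell,\cdot}$. Two lines $\ell$, $m$ of different directions meet in exactly one point $y$. By \eqref{eq.incidence}, $A_\ell$ and $A_m$ generate $A_y$, and in particular they commute. If $\ell_0$ has the same direction as $\ell$, pick $y \in \ell_0$ and let $m$, $n$ be the two other lines through $y$. Then $A_{\ell_0} \subset A_y = A_m \vee A_n$ commutes with $A_\ell$. So all entries of all four matchings commute.

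Realize them as characteristic functions on a measure space. Almost every point of this space gives a bijection of $\Gamma^2$ that preserves the lines of each direction. This bijection has the form $(a,b) \mapsto (\varphi_1(a),\varphi_2(b))$, with $\varphi_1(a) \varphi_2(b)^{-1} = \varphi_3(ab^{-1})$. After composing with an element of $\Gamma^3$, we have $\varphi_1(1) = \varphi_2(1) = 1$. Then $\varphi_1 = \varphi_2 = \varphi_3$ is an automorphism of $\Gamma$, hence inner. So the bijection is given by a unique element of $\Gamma^3$.

The projections $w(k) = \bigwedge_y f_{y,ky}$, $k \in \Gamma^3$, thus have sum $c$. They satisfy $\si_g \si'_{g'}(w(k)) = w(g' k g^{-1})$, and we put $w = w(1)$.

\medskip
{\bf End of the proof.} Fix an edge $K$. Let $\pi$ run through the bijections of $K$ onto an edge of $\cG'$. Each $\pi$ induces an isomorphism $G_K \to G'_{\pi(K)}$, which we also denote by $\pi$. Parts 1--4 provide projections $w_\pi$ that are fixed by all $\si_g \si'_{\pi(g)}$, $g \in G_K$, and that satisfy $\sum_\pi \sum_{g' \in G'} \si'_{g'}(w_\pi) = 1$.

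So $e = \sum_\pi w_\pi$ is a $\theta$-invariant fundamental domain for $G'$, and $\Tr(e) = \Tr(p') < \infty$. By symmetry, $G$ also has a $\theta$-invariant fundamental domain. By Lemma \ref{lem.unique}, any two $\theta$-invariant fundamental domains, for either action, coincide. So $e$ is a fundamental domain for both actions, it is unique, and it does not depend on $K$.

For $s \in K$, put $u_{s,s'} = \sum_{\pi(s) = s'} w_\pi$. These projections have the stated invariance and $\sum_{s'} u_{s,s'} = e$. If $K = \{s,t\}$, then $u_{s,s'}$ commutes with $u_{t,t'}$, and the product is zero unless $s' \sim t'$. For $a \in \Gamma \setminus \{1\}$, we have
$$\si_{a_s} \si'_{a_{s'}}(e) = \sum_{t' \in S'} \si'_{a_{s'} a_{t'}^{-1}}(u_{s,t'}) \; , \quad\text{so that}\quad u_{s,s'} = e \, \si_{a_s} \si'_{a_{s'}}(e) \; .$$
The last expression does not involve $K$ and is symmetric in $G$ and $G'$. Exchanging their roles, we get the remaining conditions of a quantum isomorphism.
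\end{proof}

\begin{proposition}\label{prop.converse}
If there is a quantum isomorphism $(u_{s,s'})$ between $\cG$ and $\cG'$ in a tracial von Neumann algebra $N$, then $G = G_\cG$ and $G' = G_{\cG'}$ are von Neumann equivalent.
\end{proposition}
\begin{proof}
Let $\lambda$ and $\rho$ be the left and right regular representations of $G'$. The formulas
$$\alpha(\gamma) = 1 \ot \lambda_\gamma \quad\text{and}\quad \alpha(a_s) = \sum_{s' \in S'} u_{s,s'} \ot \lambda_{a_{s'}}$$
respect the defining relations of $G$. They define a homomorphism from $G$ to the unitary group of $N \ovt L(G')$. On $\cM = N \ovt B(\ell^2(G'))$, define the commuting actions $\si_g = \Ad \alpha(g)$ and $\si'_{g'} = \Ad(1 \ot \rho_{g'})$. Let $e_0$ be the projection onto $\C \delta_1$. Then $e = 1 \ot e_0$ is a fundamental domain of finite trace for $G'$. We prove that it is one for $G$.

Let $(a_1)_{s_1} \cdots (a_n)_{s_n}$ be reduced and assume that $u_{s_1,t_1} \cdots u_{s_n,t_n} \neq 0$. We claim that $(a_1)_{t_1} \cdots (a_n)_{t_n}$ is reduced. Otherwise, there are $i < j$ with $t_i = t_j$ and $t_k \sim t_i$ for all $i < k < j$. Then $u_{s_i,t_i}$ commutes with these $u_{s_k,t_k}$. Moving it to the right in the nonzero product, we find that $s_k \sim s_i$ for all $i < k < j$, and finally that $s_i = s_j$. This is absurd.

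By the claim, $e \alpha(g) e = 0$ for all $g \neq 1$. So the projections $\si_g(e)$ are orthogonal. Their sum $f$ is $G$-invariant. For $\gamma, a \in \Gamma$ and $s' \in S'$, we have
$$\si'_{\gamma^{-1}}(e) = \si_\gamma(e) \leq f \quad\text{and}\quad \si'_{a_{s'}^{-1}}(e) = \sum_{s \in S} \si_{a_s}(u_{s,s'} \ot e_0) \leq f \; .$$
So $\si'_{g'}(f) \leq f$ for all $g'$ in a symmetric generating set of $G'$. Then $f$ is $G'$-invariant and $f \geq e$, so that $f = 1$.
\end{proof}

\section{Superrigidity for amenable couplings}\label{sec.superrigid}

Composing an amenable coupling with its opposite need not give an amenable coupling: for $B(\ell^2(\Lambda))$, one gets an amplification of $L(\Lambda)$. The main point of the next proof is that the canonical quantum automorphism nevertheless lies in an amenable finite algebra.

\begin{theorem}\label{thm.superrigid}
Let $\cG$ be an admissible graph, all of whose quantum automorphisms in amenable finite von Neumann algebras are trivial. Let $\cM$ be an amenable coupling between $G = G_\cG$ and a group $\Lambda$, with respective fundamental domains $p$ and $q$. Then there is a homomorphism $\delta : \Lambda \to G$ with finite kernel such that
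$$[G : \delta(\Lambda)] \, \Tr(p) = |\ker \delta| \, \Tr(q) \; .$$
\end{theorem}
\begin{proof}
The algebra $\Omega = (\cM \ovt \cM)^\Lambda$ is a coupling of $G$ with itself, with actions $\si \ot \id$ and $\id \ot \si$. Take $e$ and $u_{s,s'}$ as in Theorem \ref{thm.structure}. By uniqueness, $e$ is invariant under the flip. For every normal state $\om$ on $\cM$, the $G$-translates of $(\om \ot \id)(e)$ have sum $1$. Therefore,
\begin{equation}\label{eq.slice}
(\id \ot \Tr)(e) = \Tr(p) \, 1 \; .
\end{equation}

We next work in $(\cM \ovt \cM \ovt \cM)^\Lambda$, with the trace $\Tr_\Lambda$ and the action $\theta_\gamma = \si_\gamma \ot \si_\gamma \ot \si_\gamma$ of $\Gamma$. We use the leg numbering notation. Both $e_{13}$ and $e_{23}$ are $\theta$-invariant fundamental domains for the action $\id \ot \id \ot \si$ of $G$. Computing with the fundamental domain $q \ot 1 \ot 1$ and using \eqref{eq.slice}, we get
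$$\Tr_\Lambda(e_{12} e_{13} e_{12}) = \Tr(p) \, \Tr_\Lambda(e) < \infty \; .$$
Let $y$ be $e$ or one of the $u_{s,s'}$. Then $y_{12} e_{13}$ is $\theta$-invariant and square integrable. By Lemma \ref{lem.unique}, $y_{12} e_{13} = e_{13} y_{12} e_{13}$, so that $y_{12}$ commutes with $e_{13}$. Applying the same lemma with $f = e_{23}$, we also get $e_{12} e_{13} \leq e_{23}$.

Let $\cA \subset \cM$ be generated by the slices $(\id \ot \om)(e)$, $\om \in \cM_*$. By the previous paragraph, $\cA$ is abelian and all $u_{s,s'}$ commute with $\cA \ot 1$. By flip invariance, $e \in \cA \ovt \cA$. Write $\cA = L^\infty(Z)$ and $e = 1_T$ with $T \subset Z \times Z$. Up to null sets, $T$ is symmetric and transitive, and its sections $T_x$ are nonnull by \eqref{eq.slice}. So for almost every $x$, almost every point of $T_x$ has the same section as $x$. Any two such sections are equal or disjoint. We thus find countably many nonzero projections $(a_\xi)_{\xi \in X}$ with
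$$\sum_{\xi \in X} a_\xi = 1 \quad\text{and}\quad e = \sum_{\xi \in X} a_\xi \ot a_\xi \; .$$
They are the minimal projections of $\cA$. Since $e$ is a fundamental domain for $\id \ot \si$, every $a_\xi$ is a fundamental domain for $G$. In particular, $\Tr(a_\xi) = \Tr(p) < \infty$.

As $u_{s,s'} \leq e$ commutes with all $a_\xi \ot 1$, we find that
$$u_{s,s'} \in \bigoplus_{\xi \in X} \; (a_\xi \cM a_\xi) \ovt (a_\xi \cM a_\xi) \; .$$
This von Neumann algebra is finite and amenable. By assumption, $u_{s,s} = e$ for all $s$. So by Theorem \ref{thm.structure}, $e$ is fixed by $\si_g \ot \si_g$ for all $g$ in a generating set of $G$, and hence for all $g \in G$.

It follows that both $G$ and $\Lambda$ preserve $\cA$, and thus act on $X$ by commuting actions. The action of $G$ is free and transitive, because each $a_\xi$ is a fundamental domain. So $\Lambda$ acts on $X \cong G$ by right translation, through a homomorphism $\delta : \Lambda \to G$. For every $\Lambda$-orbit $O \subset X$, summing $\Tr(q \, \cdot)$ over the $\Lambda$-translates of one $a_\xi$, $\xi \in O$, gives
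$$\Tr(p) = |\ker \delta| \sum_{\xi \in O} \Tr(q a_\xi) \; .$$
So $\ker \delta$ is finite. Summing over the orbits gives the formula.
\end{proof}

\begin{corollary}\label{cor.superrigid}
Let $G$ be as in Theorem \ref{thm.superrigid}.
\begin{enumerate}
\item If $\Lambda$ is joined to $G$ by a finite chain of amenable couplings, there is a homomorphism $\Lambda \to G$ with finite kernel and with image of finite index.
\item If $L(\Lambda) \cong L(G)$, then $\Lambda \cong G$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) We argue by induction on the length of the chain. If $\Lambda_1$ has such a homomorphism, it is measure equivalent to $G$. By Section \ref{sec.couplings}, an amenable coupling between $\Lambda_1$ and $\Lambda_2$ then gives an amenable coupling between $G$ and $\Lambda_2$. Theorem \ref{thm.superrigid} applies to it.

(ii) We have an amenable coupling with $\Tr(p) = \Tr(q)$. Since $\Lambda$ is icc, the finite normal subgroup $\ker \delta$ is trivial. So $\delta$ is bijective.
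\end{proof}

\section{Graphs from linear systems and proof of the main theorems}\label{sec.graphs}

By a \emph{linear system}, we mean a countable set $V$ of variables and a nonempty set $\cE$ of three-element subsets of $V$, called equations, such that every variable occurs in a finite, nonzero number of equations. Let $b : \cE \to \{\pm 1\}$. A \emph{$b$-solution} in a nonzero von Neumann algebra is a family of self-adjoint unitaries $(x_v)_{v \in V}$ such that for every $\eps \in \cE$, the $x_v$ with $v \in \eps$ commute and have product $b(\eps)$. For $b = 1$, these relations define the \emph{solution group} of \cite{CLS17}.

We define a graph $\cG(b)$. Every variable $v$ gives a \emph{class} of two vertices $(v,\pm 1)$. Every equation $\eps$ gives a class of four vertices, namely the maps $\om : \eps \to \{\pm 1\}$ with product $b(\eps)$. We join $\om$ to $(v,\om(v))$ for all $v \in \eps$. Enumerate the classes as $C_1,C_2,\ldots$, independently of $b$, in such a way that $|C_1| = 2$ and that the last class, if there is one, has four elements. Add a path $r_1,d_1,r_2,d_2,\ldots$ with one vertex $r_i$ for each class, and join $r_i$ to all vertices of $C_i$. If the system is finite, the path ends with the last $r_i$. The graph $\cG(b)$ is admissible.

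\begin{lemma}\label{lem.graphs}
A von Neumann algebra contains a quantum isomorphism between $\cG(b)$ and $\cG(b')$ if and only if it contains a $bb'$-solution. If it contains a nontrivial quantum automorphism of $\cG(b)$, it contains a $1$-solution in which some $x_v \neq 1$.
\end{lemma}
\begin{proof}
Given a $bb'$-solution, define
$$u_{(v,i),(v,j)} = \frac{1 + ij \, x_v}{2} \; , \quad u_{\om,\om'} = \prod_{v \in \eps} \frac{1 + \om(v)\om'(v) \, x_v}{2} \; , \quad u_{r_i,r_i} = u_{d_i,d_i} = 1 \; ,$$
where $\om$, $\om'$ belong to the same equation $\eps$. Let all other entries be zero. The entries attached to $\eps$ and to its variables are spectral projections of the commuting $x_v$, $v \in \eps$, and one reads off that $u$ is a quantum isomorphism.

Conversely, let $u$ be a quantum isomorphism. Say that $u$ \emph{preserves} a pair of vertex sets $(D,D')$ if $u_{t,t'} = 0$ whenever exactly one of $t \in D$ and $t' \in D'$ holds. If this is so and $u_{s,s'} \neq 0$, the number of neighbors of $s$ in $D$ equals the number of neighbors of $s'$ in $D'$. To see this, sum $u_{s,s'} u_{t,t'}$ over all pairs of such neighbors, in both orders.

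The $d_i$ are the only vertices of degree $2$, so their set is preserved. Among their neighbors, $r_1$ is the only vertex of degree $3$. So $\{r_1\}$ is preserved. Following the path, every $\{d_i\}$ and every $\{r_i\}$ is preserved. Hence so is every class $C_i$.

The $2 \times 2$ block of a variable $v$ must then be of the form $u_{(v,i),(v,j)} = (1 + ij \, x_v)/2$ for a self-adjoint unitary $x_v$. Let $v \in \eps$. Since $u_{\om,\om'} u_{(v,\om(v)),(v,j)} = 0$ unless $j = \om'(v)$, we get
$$x_v = \sum_{\om'} \om(v) \om'(v) \, u_{\om,\om'} \quad\text{for every $\om$ in the class of $\eps$.}$$
So $(x_v)$ is a $bb'$-solution. If $b = b'$ and all $x_v = 1$, the same formula shows that $u$ is trivial.
\end{proof}

\begin{lemma}\label{lem.system}
There is a finite linear system and a map $b$ with the following properties.
\begin{enumerate}
\item In every $1$-solution in an amenable finite von Neumann algebra, all $x_v$ equal $1$.
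\item There is a $b$-solution in a tracial von Neumann algebra, but none in $\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cR$ be the unital $\F_2$-algebra with generators $s_0,s_1,t_0,t_1$ and relations $t_i s_j = \delta_{ij}$. It is nonzero, as it acts on a vector space of infinite dimension. It has no nonzero finite quotient: in a finite ring, $t_0 s_0 = 1$ implies $s_0 t_0 = 1$, whence $s_1 = s_0 t_0 s_1 = 0$ and $1 = t_1 s_1 = 0$.

The Steinberg group $\Sigma = \St_4(\cR)$ has generators $x_{ij}(r)$, with $1 \leq i \neq j \leq 4$ and $r \in \cR$, and relations
\begin{align*}
& x_{ij}(r) x_{ij}(r') = x_{ij}(r+r') \; , \qquad [x_{ij}(r),x_{kl}(r')] = 1 \;\;\text{if $j \neq k$ and $i \neq l$,}\\
& [x_{ij}(r),x_{jk}(r')] = x_{ik}(rr') \;\;\text{if $i \neq k$.}
\end{align*}
For every finitely presented ring, $\St_4$ is finitely presented \cite{KM99} and has property~(T) \cite{EJ10}. The element $x_{12}(1)$ has order $2$, since it maps to a nontrivial elementary matrix.

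Given a finite quotient of $\Sigma$, the elements $r$ for which all $x_{ij}(r)$ become trivial form an ideal of finite index in $\cR$. So $\Sigma$ has no nontrivial finite quotient. By Malcev's theorem, it has no nontrivial finite dimensional representation.

We claim that every homomorphism $\pi$ from $\Sigma$ to the unitary group of an amenable finite von Neumann algebra is trivial. Otherwise, after removing the trivial summand of $A = \pi(\Sigma)''$, the representation of $\Sigma$ on $L^2(A) \neq \{0\}$ has no invariant vector. Since $A$ is amenable and finite, the conjugation representation on the Hilbert--Schmidt operators on $L^2(A)$ has almost invariant vectors. By property~(T), it has an invariant vector. So $L^2(A)$ has a nonzero finite dimensional subrepresentation, which is absurd.

We next realize $\Sigma$ as the solution group of a finite system. Let $\cR_m$ be the finite set spanned by the monomials of length at most $m$. Define $\Sigma_m$ by the generators and relations above that only involve elements of $\cR_m$. Every $\Sigma_m$ is generated by the $x_{ij}(r)$ with $r \in \cR_1$. So the maps $\Sigma_m \to \Sigma_{m+1}$ are surjective. Since their direct limit $\Sigma$ is finitely presented, $\Sigma_m = \Sigma$ for some $m$.

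Take the $x_{ij}(r)$ with $r \in \cR_m \setminus \{0\}$ as variables. The additivity relations are equations, or say that a variable is an involution. We express that distinct variables $y$ and $z$ commute by an equation $\{y,z,w\}$ with a new variable $w$. For the last relation with $rr' \neq 0$, we use a variant of the magic square \cite{Mer90}, in the spirit of \cite{Slo20}. Let $l$ be the fourth index and put
$$x = x_{ik}(rr') \; , \quad y = x_{ij}(r) \; , \quad z = x_{jk}(r') \; , \quad y' = x_{il}(r) \; , \quad z' = x_{lk}(r') \; .$$
Add new variables $w_1,\ldots,w_6$ and the equations
\begin{align*}
& \{y,y',w_1\} \; , \;\; \{z,z',w_2\} \; , \;\; \{y,z',w_3\} \; , \;\; \{y',z,w_4\} \; ,\\
& \{w_1,w_2,w_5\} \; , \;\; \{w_3,w_4,w_6\} \; , \;\; \{w_5,w_6,x\} \; .
\end{align*}
They imply that $w_5 = (yz)(y'z')$ and $w_6 = (yz)(z'y')$, and thus that $[y',z'] = x$. Conversely, they can be satisfied in $\Sigma$, where $[y,z] = [y',z'] = x$ commutes with $y,z,y',z'$, and where $y,z$ commute with $y',z'$. All new variables are words in the old ones. So the solution group is $\Sigma$.

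Finally, take the magic square itself: nine variables in a $3 \times 3$ array, with the rows and columns as equations. Attach to each of these nine variables a copy of the system above, identifying the variable with $x_{12}(1)$. Then (i) holds by the claim.

Let $b$ be $-1$ on the last column of the square and $1$ on all other equations. Multiplying the six equations of the square, we see that there is no $b$-solution in $\C$. By \cite{Mer90}, the square has a $b$-solution in $M_4(\C)$ consisting of Pauli matrices of trace zero. Also $x_{12}(1) \in L(\Sigma)$ is a self-adjoint unitary of trace zero. Taking nine successive tracial amalgamated free products with $L(\Sigma)$ over $\C^2$, we extend this solution to the entire system.
\end{proof}

We can now prove Theorems \ref{thm.A} and \ref{thm.B}. Take a nonempty countable set $I$ and form the disjoint union of copies, indexed by $I$, of the system in Lemma \ref{lem.system}. For $J \subset I$, let $b_J$ be equal to $b$ on the copies in $J$ and equal to $1$ on the others. Put $G^J = G_{\cG(b_J)}$.

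\begin{theorem}\label{thm.final}
The groups $G^J$, $J \subset I$, are icc and are all von Neumann equivalent. Each of them satisfies the conclusions of Corollary \ref{cor.superrigid}. If $J \neq J'$, then $G^J$ and $G^{J'}$ cannot be joined by a finite chain of amenable couplings. If $I$ is finite, the groups are finitely presented.
\end{theorem}
\begin{proof}
The groups are icc by Lemma \ref{lem.groups}(i), and they are finitely presented when the graphs are finite. By Lemma \ref{lem.system}(ii), there is a $b_J b_{J'}$-solution in a tracial von Neumann algebra. So $G^J$ and $G^{J'}$ are von Neumann equivalent by Lemma \ref{lem.graphs} and Proposition \ref{prop.converse}. By Lemmas \ref{lem.graphs} and \ref{lem.system}(i), each $\cG(b_J)$ satisfies the hypothesis of Theorem \ref{thm.superrigid}.

Assume that $G^J$ and $G^{J'}$ are joined by a chain of amenable couplings. By Corollary \ref{cor.superrigid}(i), they are measure equivalent. Theorem \ref{thm.structure} and Lemma \ref{lem.graphs} then give a $b_J b_{J'}$-solution in an abelian von Neumann algebra. Applying a character, we get a solution in $\C$. By Lemma \ref{lem.system}(ii), $J = J'$.
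\end{proof}

Taking for $I$ a singleton gives the two finitely presented groups in Theorem \ref{thm.A}. Taking $I = \N$ gives the family of continuum many groups.

\end{document}
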